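\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\bh}{\mathbf h}
\newcommand{\bj}{\mathbf j}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\step}[1]{\par\vspace{2mm}\noindent\emph{#1}}

\begin{document}

\title{\Large\textbf{Mixing actions and W$^*$-superrigidity of linear
groups over integral domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 3$ and let $R$ be a countable integral domain which is not
algebraic over a finite field. We prove that $PSL_n(R)$ is determined,
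among all countable groups, by its von Neumann algebra. The same holds
for every lattice in $PSL_n(k)$, where $k$ is any local field. This
establishes Connes' rigidity conjecture for the universal lattices
$PSL_n(\mathbb Z[x_1,\ldots,x_d])$ and for $PSL_n(\mathbb F_q[t])$. We
also show that every embedding of one of these factors into
$L(\Lambda)$, where $\Lambda$ is a subgroup of $PGL_n$ over an
arbitrary field, comes from an embedding of groups. As an application,
we classify the MASA's that arise from their abelian subgroups.
\end{abstract}

\section{Introduction}

Let $\Gamma$ and $\Lambda$ be countable groups, with canonical
unitaries $u_\gamma\in L(\Gamma)$ and $v_\lambda\in L(\Lambda)$. A
$*$-homomorphism $\theta:L(\Gamma)\to L(\Lambda)$ is \emph{standard} if
$$
\theta(u_\gamma)=\chi(\gamma)\,w\,v_{\delta(\gamma)}\,w^*
\quad\forall\gamma\in\Gamma
$$
for a character $\chi$, a homomorphism $\delta:\Gamma\to\Lambda$ and a
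unitary $w\in L(\Lambda)$. The group $\Gamma$ is
\emph{W$^*$-superrigid} if every isomorphism of $L(\Gamma)$ onto a
group von Neumann algebra is standard. A.~Connes conjectured in
\cite{Co} that ICC groups with property (T) are determined by their
factors. The first W$^*$-superrigid groups were found by A.~Ioana,
S.~Popa and S.~Vaes \cite{IPV}, and the first ones with property (T) by
I.~Chifan, A.~Ioana, D.~Osin and B.~Sun \cite{CIOS}.

\par\vspace{3mm}\noindent
\textbf{Example.} The conjecture fails in general, as was shown
independently by OpenAI and by S.~Zhou (see \cite{Zh}). Zhou's two
groups are semidirect products of an abelian group by
$SL_3(\mathbb F_2[t])\times Sp_4(\mathbb F_2)$. We will see that
$SL_3(\mathbb F_2[t])$ itself is W$^*$-superrigid.

\par\vspace{3mm}
The closest earlier results are in the preprints \cite{OA1,OA2}. They
prove the conjecture, and classify the bimodules of finite index, for
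ICC groups commensurable with property (T) lattices over local fields
\emph{of characteristic zero}. Two classical families of Kazhdan groups
lie outside that class. One consists of the higher rank lattices in
positive characteristic. The other consists of the groups $EL_n(R)$
generated by the elementary matrices over a finitely generated ring
\cite{EJ}, such as Shalom's universal lattices
$SL_n(\mathbb Z[x_1,\ldots,x_d])$.

\par\vspace{3mm}
Fix $n\geq 3$. We say that $\Gamma$ belongs to the class $\mathcal C_n$
if one of the following holds:
\begin{enumerate}
\item[(a)] $\Gamma$ is a subgroup of $GL_n(R)/R^\times$ containing the
image of $EL_n(R)$, where $R$ is a countable integral domain which is
not algebraic over a finite field;
\item[(b)] $\Gamma$ is a lattice in $PSL_n(k)$, where $k$ is a local
field of any characteristic.
\end{enumerate}
These groups are ICC. Every infinite finitely generated domain is
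allowed in (a).

\begin{thm}\label{A}
Every group in $\mathcal C_n$ is W$^*$-superrigid.
\end{thm}

\begin{thm}\label{B}
Let $\Gamma\in\mathcal C_n$, let $F$ be any field and let $\Lambda$ be
any countable subgroup of $PGL_n(F)$. Then every nonzero normal
$*$-homomorphism $L(\Gamma)\to L(\Lambda)$ is unital and standard.
\end{thm}

For lattices in characteristic zero, including the $S$-arithmetic
groups in (a), Theorem \ref{A} is contained in \cite{OA2}. We do not
use \cite{OA1,OA2}. Theorem \ref{B} has no hypothesis on the index, on
the relative commutant, or on the discreteness of $\Lambda$.

\par\vspace{3mm}
Our starting point is the article \cite{JS} of P.~Jolissaint and
Y.~Stalder. They show that a pair $L(\Gamma_0)\subset L(\Gamma)$, with
$\Gamma_0$ abelian, detects two combinatorial properties of
$(\Gamma,\Gamma_0)$ through the mixing properties of the action by
conjugation. For $\Gamma\in\mathcal C_n$, such a MASA turns out to
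remember the whole pair of groups (Corollary \ref{masa}).

\par\vspace{3mm}
Section 2 introduces mixing actions on semifinite algebras and the
operator valued measures attached to them. Section 3 proves a
noncommutative cocycle superrigidity theorem for $SL_n$. Its main
difficulty is to show that certain boundary measures are projection
valued and commute with each other. Section 4 applies that theorem at
infinitely many places of $F$ simultaneously, since finitely many need
not make $\Lambda$ discrete, and proves Theorems \ref{A} and \ref{B}.
Section 5 contains examples.

\par\vspace{3mm}
Several ideas are borrowed. The general scheme is that of Margulis and
Zimmer \cite{Ma,Zi}, and commuting actions on a semifinite algebra are
the setting of \cite{IPR}. The use of boundaries that are small at
infinity comes from \cite{Oz,BIP}. The isometry in Proposition
\ref{center} is the Galois map, see \cite{DC}. The passage from
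embeddings to superrigidity through the comultiplication is that of
\cite{IPV}.

\section{Covariant measures}

Let $k$ and $k'$ be local fields, archimedean or not, and put
$$
G=SL_n(k),\qquad V=k'^{\,n},\qquad H=PGL(V).
$$
For $0\leq i\leq n-2$, let $S_i\cong SL_{n-i}(k)$ be the lower right
block of $G$. Von Neumann algebras have separable predual, and actions
are continuous. We use repeatedly the Howe--Moore theorem \cite{HM}: if
$\pi$ is a unitary representation of $SL_m(k)$, $m\geq2$, then $\pi(g)$
converges weakly, as $g\to\infty$, to the projection onto the invariant
vectors.

\begin{defn}
A \textbf{system} is a von Neumann algebra $M$ with a normal faithful
semifinite trace $\Tr$ and commuting trace preserving actions $\sigma$
of $G$ and $\alpha$ of $H$, which has a \textbf{cutoff}: an element
$c\in M_+$ such that
$$
\Tr(c)<\infty,\qquad \int_H\alpha_h(c)\,dh=1.
$$
It is \textbf{mixing} if $L^2(M)$ has no nonzero $G$-invariant vector,
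and \textbf{ergodic} if $M^{G\times H}=\mathbb C$.
\end{defn}

Put $N=M^H$ and $\tau=\Tr(c\,\cdot)|_N$. By Fubini's theorem,
$\Tr(x)=\tau(\int\alpha_h(x)dh)$ for $x\geq0$. Hence $\tau$ is a
faithful normal finite trace, independent of $c$ and $G$-invariant. If
$T$ is an unbounded subgroup of $G$, the Howe--Moore theorem gives
$N^T=N^G$, and also $L^2(M)^T=0$ if the system is mixing.

\begin{lem}\label{nostate}
A mixing system has no $S_i$-invariant state, normal or not.
\end{lem}
\begin{proof}
The group $S_{n-2}=SL_2(k)$ normalizes a unipotent subgroup $k^2$ of
$G$, which has no invariant vector in $L^2(M)$. By Day's convexity
argument and the Powers--St\o rmer inequality, an invariant state gives
a net of unit vectors in $L^2(M)$ which is asymptotically invariant
under each element of $S_{n-2}$. Push their spectral measures for $k^2$
to $\mathbb P^1(k)$. A limit point is an $SL_2(k)$-invariant
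probability measure on $\mathbb P^1(k)$, and there is none.
\end{proof}

A \emph{covariant measure} on an $H$-space $Y$ is a weakly countably
additive map $E$ from the Borel subsets of $Y$ to $M_+$ such that
$E(Y)\leq1$ and $\alpha_h(E(C))=E(hC)$. We write $E(f)=\int f\,dE$. The
group $G$ acts on covariant measures through $\sigma$. Convergence of
measures means weak convergence of $E(f)$ for $f\in C_0(Y)$.

We call $E$ \emph{sharp} if it is projection valued and $E(Y)=1$. We
then think of it as a \emph{random point} $\by$ of $Y$ and write
$f(\by)$ for $E(f)$. Countably many commuting random points are
ordinary random variables. Recall that if $E(Y)=1$ and $E(C)$ is a
projection, then $E(C)$ commutes with the range of $E$.

\par\vspace{3mm}
We need two general facts.

(I) Let $L$ be a closed subgroup of $H$. If an $H$-algebra has a sharp
covariant measure on $H/L$ with values in its centre, then it is an
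induced algebra
$$
\Ind_L^HB=(L^\infty(H)\ot B)^L
$$
\cite[Theorem 10.5]{Ta}, and its fixed point algebra is $B^L$. Actions
that commute with $H$ and fix the measure come from actions on $B$.
Covariant measures on $H\times_LY_0$ above the given one correspond to
$L$-covariant $B$-valued measures of mass $1$ on $Y_0$. Indeed, for
$f\in C_0(H\times_L Y_0)$, the element $E(f)$ is a norm continuous
function on $H$, which can be evaluated at $1$.

(II) Suppose that a self-adjoint family of operators is represented on
$\mathcal H$ and on $\mathcal K$, and that the ranges of the
intertwiners $\mathcal H\to\mathcal K$ span a dense subspace. By polar
decomposition and maximality, there are intertwining partial isometries
$W_i$ with $\sum W_iW_i^*=1$.

\begin{lem}\label{dil}
Let $S=S_i$ and let $\Phi\neq0$ be an $S$-invariant covariant measure
on $H/L$. There is a von Neumann algebra $B$, with commuting actions of
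$L$ and $S$, such that:
\begin{enumerate}
\item[(1)] $B^L$ has a faithful normal $S$-invariant state;
\item[(2)] there is a unital positive $S$-equivariant map $M\to B$;
\item[(3)] there is a normal positive $S\times H$-equivariant map
$\Ind_L^HB\to M$ through which every covariant measure on
$H\times_LY_0$ with image $\Phi$ comes from an $L$-covariant $B$-valued
measure of mass $1$ on $Y_0$.
\end{enumerate}
If $\Phi$ is sharp, then $\Ind_L^HB=\Phi'\cap M$.
\end{lem}
\begin{proof}
Let $\Phi=v^*\tilde\Phi v$, $v:L^2(M)\to\mathcal K$, be the minimal
Naimark dilation. The formulas
$$
x'\tilde\Phi(C)v\xi=\tilde\Phi(C)vx'\xi,\qquad
(s,h)\,\tilde\Phi(C)v\xi=\tilde\Phi(hC)v\,\sigma_s\alpha_h\xi
$$
define representations of $M'$ and of $S\times H$ on $\mathcal K$. Let
$\tilde B$ be the commutant of $M'$ and $\tilde\Phi$ in
$B(\mathcal K)$. By (I), $\tilde B=\Ind_L^HB$. The map $x\mapsto v^*xv$
sends $\tilde B$ to $M$ and is faithful. Composing it with $\tau$ gives
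(1). By the Radon--Nikodym theorem for completely positive maps, every
$M$-valued measure dominated by $\Phi$ equals $v^*x\tilde\Phi(\cdot)v$
for a unique positive $x\in\tilde B$. This gives (3).

The operators $\tilde\Phi(C)v$ intertwine $M'$ and $S$. Take $W_i$ as
in (II). Send $x\in M$ to $\sum W_ixW_i^*$, average over the abelian
unitary group of $\tilde\Phi''$ to land in $\tilde B$, and apply a
normal state of $L^\infty(H)$. This gives (2).
\end{proof}

\begin{prop}\label{limit}
Let $Q$ be a parabolic subgroup of $H$, let $D=Q/Q_0$ be the product of
the projective groups of some of its diagonal blocks, and let $K_D$ be
a compact subgroup of $D$. Let $E$ be a covariant measure on
$Y=H\times_Q(D/K_D)$ whose image on $H/Q$ is invariant under $S=S_i$.
\begin{enumerate}
\item[(1)] As $s\to\infty$ in $S$, $\sigma_sE$ converges to an
$S$-invariant measure.
\item[(2)] If the system is mixing and $Q_0$ is solvable, the limit is
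$0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma \ref{dil}, $E$ comes from a $D$-covariant measure $E_0$ on
$D/K_D$ with values in $B^{Q_0}$. Let $\varphi$ be the invariant state
on $B^Q$. Then $\psi(x)=\varphi(\int_D\alpha_d(x)\,dd)$ is a normal
faithful $S$-invariant weight on $B^{Q_0}$. It is finite on $x=E_0(f)$
for $f\in C_c(D/K_D)_+$, so it is semifinite. By the Howe--Moore
theorem, $\sigma_s(x)$ converges weakly in $L^2(\psi)$ to an invariant
vector. The GNS map is injective and weakly closed. Hence $\sigma_s(x)$
converges weakly in $B$ to an invariant element.

(2) Here $Y=H/L$ with $L$ amenable. If the limit were nonzero, apply
Lemma \ref{dil} to it. Averaging over $L$ gives an $S$-equivariant map
$B\to B^L$. We would get an $S$-invariant state on $M$, contrary to
Lemma \ref{nostate}.
\end{proof}

Let $K$ be the standard maximal compact subgroup of $H$ and let
$X=H/K$. Let $\bar H$ be the closure of $H$ in
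$\prod_{i=1}^{n-1}\mathbb P(\operatorname{End}\bigwedge^iV)$, and put
$\bar X=\bar H/K$. This is the maximal Satake compactification. The
Cartan decomposition gives the following description.

The $H$-orbits $X_I$ are indexed by the set
$I\subset\{1,\ldots,n-1\}$ of components that have rank one. A point of
$X_I$ is a flag with dimension set $I$, determined by the ranges of
these components, together with a point of the space $X$ of each graded
piece. Thus $X_\emptyset=X$, and each $X_I$ is a space $Y$ as in
Proposition \ref{limit}, with $Q_0$ solvable. The closure of $X_I$ is
$\bigcup_{I'\supset I}X_{I'}$. It is obtained by compactifying each
graded piece. Right multiplication by $H$ on $\bar H$ changes neither
$I$ nor the flag. Finally, $hK\mapsto\Vert h^{-1}\cdot\Vert$ extends
continuously to a map from $\bar X$ to the nonzero seminorms on $V$ up
to scalars. The kernel of the seminorm is the largest proper subspace
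of the flag.

The \emph{flag image} of a measure on $\bar X$ is its image in the
disjoint union of the flag varieties. A cutoff $c$ defines the
covariant measure $\Theta_c(f)=\int f(h)\alpha_h(c)dh$ on $H$, hence
one on $\bar X$. An \emph{averaging} is a pointwise weak limit $\beta$
of convex combinations of trace preserving automorphisms of $M$ that
commute with $\alpha$. Composing $\Theta_c|_{C(\bar X)}$ with $\beta$
gives a covariant measure $\beta\Theta_c$ of mass $1$ on $\bar X$.

\begin{lem}\label{coarse}
The flag image of $\beta\Theta_c$ does not depend on the cutoff $c$.
\end{lem}
\begin{proof}
Consider the functionals $\omega=\Tr(b\,\cdot)$ with $b\geq0$ and
$\int\alpha_h(b)dh\leq1$. They separate the points of $M$: take
$b=|Z|^{-1}\Theta_c(Z)^{1/2}y\,\Theta_c(Z)^{1/2}$, with $0\leq y\leq1$
and $Z$ large and compact. They form a convex set, stable under the
automorphisms that define $\beta$. By the Cauchy--Schwarz inequality,
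\begin{equation}\label{L1}
\int_H|\omega(\alpha_h(x))|\,dh\leq\Vert x\Vert_1 .
\end{equation}
Let $c'$ be another cutoff, let $\varepsilon>0$, and put
$x_z=c\,\alpha_z(c')$. For a large compact symmetric neighbourhood $Z$
of $1$, the elements $\int_Zx_z\,dz$ and $\int_Z\alpha_z^{-1}(x_z)dz$
are within $\varepsilon$ of $c$ and $c'$ in $\Vert\cdot\Vert_1$. Fix an
integer $m>|Z|\Vert c\Vert_1\Vert c'\Vert/\varepsilon$. By (\ref{L1}),
$$
|\omega(\Theta_c(f)-\Theta_{c'}(f))|\leq3\varepsilon
$$
for every $f:H\to[0,1]$ such that $|f(hz)-f(h)|\leq1/m$ for all
$z\in Z$.

Let $Y\subset\bar X$ be the preimage of a Borel set of flags. Take
$C\subset Y\subset U'$ with $C$ compact and $U'$ open. If $U$ is a
small open neighbourhood of $C$ and $\tilde U$ is its preimage in $H$,
then the closure of $\tilde UZ^mK/K$ lies in $U'$, because right
multiplication preserves flags. Apply the estimate to
$f=\frac1m\sum_{i<m}1_{\tilde UZ^i}$. It is uniform in $\omega$, so it
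passes to the limit and gives
$$
\omega(\beta\Theta_c(C))\leq\omega(\beta\Theta_{c'}(U'))+3\varepsilon.
$$
By regularity and symmetry, $\beta\Theta_c(Y)=\beta\Theta_{c'}(Y)$.
\end{proof}

\section{Mixing systems}

Fix $\varpi\in k$ with $0<|\varpi|<1$. For $1\leq i\leq n-1$, let
$$
a_i=\operatorname{diag}(1,\ldots,1,\varpi^{i-n},\varpi,\ldots,\varpi)
\in S_{i-1},
$$
where $1$ occurs $i-1$ times. For $i\leq n-2$ it commutes with $S_i$.
Let $\beta_i$ be the limit of the Ces\`aro means of the powers of
$\sigma_{a_i}$ along a fixed free ultrafilter.

\begin{prop}\label{tower}
In a mixing system, let $\beta_0$ be an averaging that commutes with
$\sigma$. Then $\beta_0\Theta_c$ is concentrated on $X$, and
$\beta_1\beta_0\Theta_c$ on $X_{\{1\}}\cup X_{\{n-1\}}$.
\end{prop}
\begin{proof}
Put $E_i=\beta_i\cdots\beta_0\Theta_c$. For $s\in S_i$ we have
$\sigma_sE_i=\beta_i\cdots\beta_0\Theta_{\sigma_s(c)}$. By Lemma
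\ref{coarse}, the flag image of $E_i$ is $S_i$-invariant. By
Proposition \ref{limit}(2), $\beta_{i+1}$ sends every measure dominated
by $E_i|_{X_I}$ to a measure on $\bigcup_{I'\supsetneq I}X_{I'}$. It
preserves the value of $\tau$ on the total mass. There are $n-1$ steps,
and $|I|\leq n-1$. Therefore $E_i$ is concentrated on the strata with
$|I|=i$.

Suppose that $E=E_1|_{X_{\{d\}}}\neq0$ with $1<d<n-1$. In the closure
of $X_{\{d\}}$, consider the open set where $I$ has no element smaller
than $d$, and the one where it has no element larger than $d$. The
measure $\beta_2E$ lives on strata with $|I|=2$, so it charges one of
these sets, say $O$. Forgetting the other block maps $O$ properly onto
a space $Y$ as in Proposition \ref{limit}. By part (1) of that
proposition, the image of $(\beta_2E)|_O$ in $Y$ is $S_1$-invariant. It
is therefore unchanged by $\beta_3,\ldots,\beta_{n-1}$. So $E_{n-1}$
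charges $O$. But $O$ misses the stratum with $|I|=n-1$.
\end{proof}

Let $\mathcal O\subset\bar X\times\bar X$ be the open set of pairs
whose two seminorms have kernels of dimension at most $1$, with zero
intersection. For $x,y\in M_+$, $\Tr(xy)$ means
$\Tr(x^{1/2}yx^{1/2})$.

\begin{lem}\label{pair}
The action of $H$ on $\mathcal O$ is proper. Moreover, if $E$ and $E'$
are of the form $\beta\Theta_c$, then for finitely many
$f_i,f_i'\in C(\bar X)_+$,
\begin{equation}\label{pairineq}
\sum_i\Tr(E(f_i)E'(f_i'))\leq\tau(1)\sup_{y,y'\in X}
\int_H\sum_if_i(hy)f_i'(hy')\,dh .
\end{equation}
In particular, $\Tr(E(C)E'(C'))<\infty$ for every compact box
$C\times C'\subset\mathcal O$.
\end{lem}
\begin{proof}
Let $(\nu_m,\nu_m')\to(\nu,\nu')$ and $(\mu_m,\mu_m')\to(\mu,\mu')$ be
normalized pairs of seminorms coming from $\mathcal O$. Suppose that
$\nu_m\circ h_m=t_m\mu_m$ and $\nu_m'\circ h_m=t_m'\mu_m'$, with
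$h_m\in GL(V)$. After rescaling and extracting, $h_m\to h\neq0$,
$\nu\circ h=t\mu$ and $\nu'\circ h=t'\mu'$. If $t=0$, the range of $h$
is the line $\ker\nu$. Then $\nu'\circ h$ is a nonzero multiple of
$\mu'$ with kernel of dimension $n-1\geq2$, which is impossible. So
$t\neq0$, and likewise $t'\neq0$. Hence
$\ker h\subset\ker\mu\cap\ker\mu'=0$. This proves properness.

For $E=\Theta_c$ and $E'=\Theta_{c'}$, the left side of
(\ref{pairineq}) is
$$
\iint\sum_if_i(hK)f_i'(hzK)\Tr(c\,\alpha_z(c'))\,dh\,dz ,
$$
and $\Tr(c\,\alpha_z(c'))dz$ is a positive measure of mass $\tau(1)$.
The general case follows because $\Tr(xy)$ is weakly lower
semicontinuous in each variable.
\end{proof}

An action of a locally compact group $D$ on $A$ is \emph{ergodic and
integrable} if $A^D=\mathbb C$ and the weight $\psi$ defined by
$\psi(x)1=\int_D\alpha_d(x)\,dd$ is semifinite.

\begin{prop}\label{center}
Let a second countable unimodular group $D$ act ergodically and
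integrably on $A$, and let $S$ be a group of automorphisms commuting
with $D$. Then $Z(A)\cong L^\infty(D/C)$ for a closed subgroup $C$, and
there is a unital positive $S$-equivariant map $A\to Z(A)$.
\end{prop}
\begin{proof}
Let $\mathcal H=L^2(A,\psi)$. The formula
$W(x\otimes\xi)(d)=\alpha_d(x)\xi$ defines an isometry
$\mathcal H\otimes\mathcal H\to L^2(D,\mathcal H)$. It intertwines
$a\otimes1$ with $\pi(a)=\int^\oplus\alpha_d(a)$ for $a\in A$. It also
intertwines $1\otimes a'$ with $1\otimes a'$ for $a'\in A'$, and
$s\otimes s$ with $1\otimes s$ for $s\in S$.

Write $Z(A)=L^\infty(\Omega,\mu)$. On $\mathcal H\otimes\mathcal H$,
the joint spectral measure of the two copies of $Z(A)$ is equivalent to
$\mu\times\mu$. On $L^2(D,\mathcal H)$ it is concentrated on the orbit
relation. So one orbit is conull.

The operators $fW$, $f\in L^\infty(D)$, are intertwiners too, and their
ranges are total. Take $W_i$ as in (II), and set
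$\Psi(x)=\sum W_i(1\otimes x)W_i^*$ for $x\in A$. This map is unital,
positive and $S$-equivariant. Its values lie in $B(L^2(D))\ot A$ and
commute with $\pi(A)$. Let $\xi_m\in L^2(D)$ be unit vectors whose
supports shrink to $1$. Then
$(\pi(a)-1\otimes a)(\xi_m\otimes\eta)\to0$ for all $a$ and $\eta$.
Hence any limit point of $(\omega_{\xi_m}\otimes\mathrm{id})\Psi$ takes
its values in $Z(A)$.
\end{proof}

Let $J$ be the space of continuous field embeddings $k\to k'$. It may
be empty.

\begin{cor}\label{rankone}
Let $D=PGL_2(k')$ act ergodically and integrably on $A$. Suppose that a
commuting action of $S=SL_2(k)$ has no invariant state. Then
$A\cong L^\infty(D)$, with $S$ acting by right translations through
some $j\in J$.
\end{cor}
\begin{proof}
The group $S$ acts on $Z(A)=L^\infty(D/C)$ through a continuous
homomorphism $\rho:S\to L/C$, where $L$ is the normalizer of $C$. By
Proposition \ref{center}, this action has no invariant state. So $L$ is
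not amenable, and $\rho$ has central kernel. In particular $L/C$ has no
open solvable subgroup. We show that $C=1$.

If $k'$ is archimedean, the Lie algebra of $L$ is a nonsolvable
subalgebra of $\mathfrak{sl}_2(\mathbb C)$, hence is simple. So $C$ is
discrete. It centralizes $L^\circ$, and is trivial.

Otherwise, let $D$ act on its tree and suppose $C\neq1$. The group $L$
fixes no end, and each of its invariant subtrees has at least three
ends. Hence $C$ has neither a fixed point nor a unique fixed end, so it
contains a hyperbolic element $g$. By \cite[Lemma 1]{Wi}, $L$ has a
compact open subgroup $U$ with $U=U_+U_-$, where
$U_\pm=\bigcap_{i\geq0}g^{\pm i}Ug^{\mp i}$. The compact groups
$g^{-i}U_+g^i$ decrease to $U_0=U_+\cap U_-$ and all have the same
image in $L/C$. Thus $U_+C=U_0C$, and likewise $U_-C=U_0C$. But $U_0$
is compact and normalized by $g$, so it fixes the axis of $g$ and is
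abelian. Then $UC/C$ is open and abelian, a contradiction.

By (I) and ergodicity, $A=L^\infty(D)$. Finally, a homomorphism
$SL_2(k)\to PGL_2(k')$ with Zariski dense image is conjugate to the one
given by a field embedding \cite[Th\'eor\`eme 8.1]{BT}. This embedding
is continuous since $\rho$ is.
\end{proof}

Let $\hat H$ be the extension of $H$ by the inverse transpose
automorphism. It acts on $X$ and on flags. Let $p_1,\ldots,p_n$ be the
coordinate points of projective space, over $k$ or over $k'$.

\begin{thm}\label{cocycle}
Every mixing system contains a unique random point $(\bh,\bj)$ of
$\hat H\times J$ such that
$$
\alpha_h\sigma_g\bigl(f(\bh,\bj)\bigr)=f(h^{-1}\bh\,\bj(g),\bj)
\quad\forall g\in G,\ h\in H.
$$
It commutes with $N^G$. For every cutoff $c$, the flag images of
$\beta_1\Theta_c$ and $\beta_2\beta_1\Theta_c$ are the random flags
$\bh(p_1)$ and $\bh(p_1\subset p_1+p_2)$.
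\end{thm}
\begin{proof}
Suppose that $(\bh,\bj)$ exists. The last assertion is clear when $c$
is a compactly supported function of $\bh$, so it holds for all $c$ by
Lemma \ref{coarse}. Translating by $G$, we see that the system
determines $\bh\,\bj(p)$ for every $p\in\mathbb P(k^n)$. This gives
uniqueness. Uniqueness gives commutation with the unitaries of $N^G$.
We prove existence by induction on $n\geq 3$.

\step{Step 1. Reduction to the ergodic case.}
We claim that $\Tr$ is semifinite on $M_1=(N^G)'\cap M$. Otherwise,
after cutting by a central projection of $N^G$, no nonzero vector of
$L^2(M)$ commutes with $N^G$. Then there are convex combinations of the
automorphisms $\Ad u$, $u\in U(N^G)$, whose values at $c$ tend to $0$
in $L^2(M)$. For a limit point $\beta_0$, the measure
$\beta_0\Theta_c$ vanishes on $X$. This contradicts Proposition
\ref{tower}.

The trace preserving expectation onto $M_1$ is equivariant, so it sends
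$c$ to a cutoff. Thus $M_1$ is a mixing system, and its fixed point
algebra $Z(N^G)$ is central. It is a direct integral of ergodic mixing
systems. By uniqueness and measurable selection, the random points of
the fibres form a measurable field. So we assume from now on that
$N^G=\mathbb C$.

\step{Step 2. Points.}
Let $P$ be the stabilizer of $p_1$ in $G$ and let $U$ be its unipotent
radical. The measure $\bar E=\beta_1\Theta_c$ is invariant under $a_1$.
It is invariant under $u\in U$ by (\ref{L1}), because
$a_1^{-m}ua_1^m\to1$. Its mass on each stratum lies in
$N^{a_1}=\mathbb C$. By Proposition \ref{tower} we may assume that
$X_{\{1\}}$ has positive mass, after composing $\alpha$ with the
inverse transpose if necessary. This composition only moves $\bh$ to
the other coset of $H$ in $\hat H$. Let $E$ be the normalized
restriction of $\bar E$ to $X_{\{1\}}$, and let $\Phi$ be its image on
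$\mathbb P(V)$.

The group $T=\langle a_1\rangle U$ is normal in $P$, so it fixes
$\sigma_gE$ for $g\in P$. Let $C,C'\subset X_{\{1\}}$ be compact, with
disjoint images in $\mathbb P(V)$. By Lemma \ref{pair},
$E(C)\,\sigma_gE(C')$ belongs to $L^2(M)$. It is $T$-invariant, so it
is zero. Thus $\Phi(C)\,\sigma_g\Phi(C')=0$ for all disjoint Borel sets
$C,C'$, and
$$
\Phi(C)=\Phi(C)\,\sigma_g\Phi(C)=\sigma_g\Phi(C).
$$
So $\Phi$ is sharp and $P$-invariant. For $p=gp_1$, $g\in G$, let
$\bx_p$ be the random point $\sigma_g\Phi$.

\step{Step 3. Pencils.}
Let $Q$ be the stabilizer of $p_1$ in $H$ and let
$D=Q/Q_0=PGL_{n-1}(k')$. Write $\Phi'\cap M=\Ind_Q^HB$, and let $A$ be
the algebra of elements of $B$ fixed by $Q_0$ and $a_1$. The action of
$D$ on $A$ is ergodic, since $N^{a_1}=\mathbb C$. It is integrable,
because of $E$. Vectors in $L^2(B^{Q_0},\psi)$ that are fixed by $a_1$
are fixed by $U$ (Mautner's lemma). Hence $U$ acts trivially on $A$,
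and $P$ preserves $A$. The amenable group $Q_0\times\langle a_1\rangle$
commutes with $S_1$. So, by Lemmas \ref{dil}(2) and \ref{nostate}, $A$
has no $S_1$-invariant state.

We claim that $A\cong L^\infty(D)$, and that $S_1$ acts by right
translations through some $j\in J$, possibly followed by the inverse
transpose. For $n=3$ this is Corollary \ref{rankone}, and no inverse
transpose is needed.

For $n\geq4$, let $\tilde A$ be the crossed product of $A$ by the
modular group of its weight $\psi$. The actions of $S_1$ and $D$ extend
to $\tilde A$, fix $L(\mathbb R)$, and preserve the canonical trace.
Let $e\in L(\mathbb R)$ be the spectral projection of a bounded
interval. The trace of $exe$, $x\in A_+$, is a fixed finite multiple of
$\psi(x)$. So $e\tilde Ae$ is a system for $(S_1,D)$. It is mixing,
because $A$ has no invariant state. Apply the induction hypothesis. By
uniqueness, the random points obtained for different $e$ fit together
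into a random point in $\tilde A$ which is fixed by the dual action. It
therefore lies in $A$. By ergodicity, its field embedding and its coset
are constant. We obtain an equivariant copy of $L^\infty(D)$ in $A$,
given by a random point $\mathbf d$ of $D$. Let
$W=\lambda(\mathbf d)\in A\ot L(D)$, where $\lambda$ is the regular
representation. For $x\in A$, let $\pi(x)\in A\ot L^\infty(D)$ be the
function $d\mapsto\alpha_d(x)$. Then $W^*\pi(x)W$ is fixed by
$\alpha\otimes\mathrm{id}$, so it lies in $1\otimes B(L^2(D))$. Hence
$x\in L^\infty(D)$, and the claim follows.

Identify $Y=H/Q_0$ with the space of surjections $y:V\to k'^{\,n-1}$ up
to scalars, on which $D$ acts by composition. We have obtained a sharp
covariant measure $\Pi$ on $Y$, that is, a random point $\by$ with
$\ker\by=\bx_{p_1}$. It satisfies
$$
\sigma_g\Pi(C)=\Pi(\rho(g)C)\quad\forall g\in P,
$$
where $\rho:P\to D$ is trivial on $U$ and is given on $S_1$ by the
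claim. Let $\kappa:Y\to X_{\{1\}}$ be the natural proper map. An
equivariant positive map into $L^\infty(D)$ is a convolution. So there
is a probability measure $\mu$ on $D$ such that
\begin{equation}\label{conv}
E(f)=\int_D f(\kappa(d\by))\,d\mu(d).
\end{equation}

\step{Step 4. Two pencils.}
Let $w\in G$ be the signed transposition of the first two coordinates,
and put $\Pi'=\sigma_w\Pi$. The group $H$ acts properly on
$$
O=\{(y,y')\in Y^2\ ;\ \ker y\neq\ker y'\}.
$$
By (\ref{conv}) and Lemma \ref{pair}, $\Pi(C)\Pi'(C')\in L^2(M)$ for
every compact box $C\times C'\subset O$. Take the spectral measures of
these vectors for the left action of $\Pi$ and the right action of
$\Pi'$. They define an $H$-invariant Radon measure $m$ on $O$, with
$m(C\times C')=\Tr(\Pi(C)\Pi'(C'))$.

The quotient measure $\bar m$ on $H\backslash O$ is finite. Indeed,
choose a continuous $\phi\geq0$ on $\mathcal O$ with
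$\int_H\phi(h\,\cdot)dh=1$. Approximate it from below by finite sums of
products of nonnegative functions. By (\ref{pairineq}), (\ref{conv})
and Fatou's lemma, the function
$\iint\phi(\kappa(dy),\kappa(d'y'))\,d\mu(d)\,d\mu(d')$ is
$m$-integrable. Its integral along each $H$-orbit is $1$.

The elementary matrices $e_{23}(t)$ belong to $S_1\cap wUw^{-1}$, so
they fix $\Pi'$. Hence $\bar m$ is invariant under
$(y,y')\mapsto(r_ty,y')$, where $r_t=\rho(e_{23}(t))$. The $r_t$ are
transvections with a common centre $\xi\in\mathbb P^{n-2}(k')$ and a
common axis. A pair in $O$ has the following $H$-invariants: the points
$\zeta=y(\ker y')$ and $\zeta'=y'(\ker y)$, and the projective
isomorphism between the quotients of $k'^{\,n-1}$ by $\zeta'$ and by
$\zeta$. Let $t\to\infty$. If $\zeta$ is off the axis, then
$r_t\zeta\to\xi\neq\zeta$. If $\zeta$ is on the axis and
$\zeta\neq\xi$, then the isomorphism tends to infinity. By Poincar\'e
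recurrence, $\zeta=\xi$ almost everywhere. Using $e_{13}(t)$, we get in
the same way $\zeta'=\xi$.

Write $\ell(y)$ for the projective line $y^{-1}(\xi)$, which passes
through $\ker y$. We have shown that $\Pi(C)\Pi'(C')=0$ whenever
$C\times C'$ misses the closed set
$$
\mathcal I=\{(y,y')\ ;\ \ker y'\in\ell(y),\ \ker y\in\ell(y')\}.
$$

\step{Step 5. The points commute.}
Let $C_1,C_2\subset Y$ be compact, with disjoint images in
$\mathbb P(V)$. Let $C'$ be a relatively compact Borel set with
$C_1\times\overline{C'}\subset O$. Then
$$
z=\Pi(C_1)\Pi'(C')\Pi(C_2)\in L^2(M).
$$
Suppose that $y_i\in C_i$, $y'\in\overline{C'}$, and that both
$(y_i,y')$ lie in $\mathcal I$. Then $\ell(y_1)=\ell(y')$, since both
lines join $\ker y_1$ to $\ker y'$. So $\ker y_2\in\ell(y_1)$. By
compactness, it follows that the spectral measure of $z$ for the left
and right actions of $\Pi$ is concentrated on the set
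$O_\xi=\{(y_1,y_2)\in O\ ;\ y_1(\ker y_2)=\xi\}$.

The spectral projections of the sets $O_\zeta$ on $L^2(M)$ are pairwise
orthogonal, and $S_1$ permutes them through $\rho$. The orbit of $\xi$
is uncountable and $L^2(M)$ is separable. So the projection of $O_\xi$
is zero, and $z=0$.

Every sufficiently small $C'$ satisfies the hypothesis with respect to
$C_1$ or to $C_2$. Summing over a partition, we see that $\Pi'$
commutes with $\bx_{p_1}$. Since $G$ is $2$-transitive on
$\mathbb P(k^n)$, every $\bx_p$ commutes with every $\sigma_g\Pi$. In
particular the $\bx_p$ commute with each other.

\step{Step 6. The collineation.}
The event $\bx_{p_1}=\bx_{p_2}$ is a projection in $N^{a_1}=\mathbb C$.
If it were $1$, then $\Phi$ would be $G$-invariant. As $a_1$ fixes $E$,
Proposition \ref{limit}(2) would give $E=0$. So $\bx_p\neq\bx_q$ almost
surely when $p\neq q$.

By Step 4, $\by(\bx_{p_2})=\xi$. Applying $\sigma_g$ gives
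$\by(\bx_{gp_2})=\rho(g)\xi$ for $g\in P$. In particular, the
stabilizer of $p_2$ in $S_1$ fixes $\xi$. This excludes the inverse
transpose when $n\geq4$, and it determines $\xi$. Therefore, for each
$p$, there is a random projective isomorphism
$$
\phi_p:\mathbb P(V/j(p))\to\mathbb P(V/\bx_p),
$$
commuting with all the $\bx_q$, which sends $j(q)$ to $\bx_q$ almost
surely for every $q\neq p$.

Let $p_0=[1:\cdots:1]$. Any $n$ of the points
$\bx_{p_0},\ldots,\bx_{p_n}$ are then independent. So there is a unique
random $\bh\in H$ with $\bh p_i=\bx_{p_i}$ for all $i$. It induces
$\phi_{p_i}$, because the two maps agree on a projective frame. If $q$
is none of the $p_i$, then $\bh^{-1}\bx_q$ lies on each of the lines
joining $j(q)$ to a $p_i$. Hence $\bx_q=\bh\,j(q)$ for every $q$. The
equivariance of $(\bh,j)$ follows from that of the $\bx_q$.
\end{proof}

\section{Superrigidity}

Let now $\Lambda$ be a countable group. Let $M_0$ carry commuting trace
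preserving actions of $G$ and $\Lambda$, and an element $c_0\geq0$ of
finite trace with $\sum_\lambda\alpha_\lambda(c_0)=1$. Put
$N=M_0^\Lambda$. A \emph{place} is a homomorphism
$\iota:\Lambda\to H_\iota=PGL_n(k_\iota)$, with $k_\iota$ a local
field. Its image need not be discrete.

The algebra $M_\iota=(L^\infty(H_\iota)\ot M_0)^\Lambda$ is a system,
with trace $\int\Tr(c_0x(h))dh$ and with $M_\iota^{H_\iota}=N$. Each
probability density $\chi\in C_c(H_\iota)$ gives the cutoff
$h\mapsto\sum_\lambda\chi(h\iota(\lambda))\alpha_\lambda(c_0)$.
Evaluation at $1$ identifies covariant measures in $M_\iota$ with
$\Lambda$-covariant measures in $M_0$. The same construction applies to
a finite product of places.

Let $t_\iota\in Z(N^G)$ be the supremum of the supports of the
$G$-invariant elements of $L^2(M_\iota)$. The corner $t_\iota$ has a
$G$-invariant cutoff, obtained by conditional expectation. The corner
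$1-t_\iota$ is mixing. Theorem \ref{cocycle} gives a random point
$(\bh_\iota,\bj_\iota)$ in $M_0$, defined on $1-t_\iota$.

Fix a set of places and a density for each. Their product defines a
covariant measure $\Theta$ on $\prod_\iota\bar X_\iota$. By Lemma
\ref{coarse}, the flag images of $\beta_1\Theta$ and
$\beta_2\beta_1\Theta$ at each place are sharp. They are trivial on
$t_\iota$, and they are given by Theorem \ref{cocycle} on $1-t_\iota$.
Each of them therefore commutes with the whole range of the measure it
comes from. We call this observation $(*)$.

\begin{lem}\label{commute}
The random points $(\bh_\iota,\bj_\iota)$ commute with each other.
\end{lem}
\begin{proof}
Consider two places, distinguished by a prime, and induce to
$H\times H'$. The random points $\bj,\bj'$ and the cosets of $\bh,\bh'$
are measurable for $\mathcal Z=Z(N^G)$. After cutting by a projection
of $\mathcal Z$ and twisting, we may assume that $\bh\in H$ and
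$\bh'\in H'$ are defined everywhere.

By $(*)$ and translation by $P$, the point $\bh'p_1$ commutes with all
the lines $\bh\,\bj(l)$, $p_1\in l$. So it commutes with the pencil
$\bh Q_0$. The same holds with the places exchanged. Thus
$(\bh p_1,\bh'p_1)$ is central in the algebra generated by $\mathcal Z$
and the two pencils. By (I), this algebra is induced from a
$D\times D'$-algebra $A$, which is generated by $\mathcal Z$ and by
random points $\mathbf d$ of $D$ and $\mathbf d'$ of $D'$. As the
pencils are fixed by $a_1$ and commute with $N^G$, we have
$A^{D\times D'}=\mathcal Z$.

Put $W=\lambda(\mathbf d)$ and $W'=\lambda(\mathbf d')$. Define a
unitary $b\in A\ot L(D)\ot L(D')$ by
$$
W_{12}W'_{13}=W'_{13}W_{12}\,b .
$$
It is fixed by $D\times D'$, so it lies in
$\mathcal Z\ot L(D)\ot L(D')$. Disintegrate over $\mathcal Z$. The
defining relation gives $(\Delta\otimes\mathrm{id})b=b_{13}b_{23}$ for
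the comultiplication $\Delta$ of $L(D)$. Since $\Delta$ is symmetric,
the second leg of $b$ generates an abelian algebra $L^\infty(\Omega)$.
In the same way, the first leg is abelian. The values $b(\omega)$ are
group-like, so $b(\omega)=\lambda(d(\omega))$, and the essential range
of $d(\cdot)$ is a commuting subset of $D$. For $s\in S_1$, the
equality $\sigma_s(b)=b$ says that $b$ commutes with
$\lambda(j(s))\otimes\lambda(j'(s))$. So this subset is normalized by
the Zariski dense group $j(S_1)$. It is therefore trivial, and $b=1$.

Thus the two pencils at $p_1$ commute, and so do the two pencils at
$p_2$. Now $\bh'$ is determined by its pencils at $p_1$ and $p_2$, and
both commute with the line $\bh(p_1+p_2)$. Translating by $G$, we find
that $\bh'$ commutes with all the lines $\bh\,\bj(l)$. These determine
$\bh$.
\end{proof}

The next lemma replaces the discreteness of $\mathbb Z$ in $\mathbb R$.
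It rests on a weak form of P\'olya's inequality for polynomials.

\begin{lem}\label{places}
Let $A$ be a finitely generated subring of a finitely generated field
$F$. There exist $\varepsilon>0$ and a random embedding $z$ of $F$ into
a local field with the following property. For every $C$, only finitely
many $a\in A$ satisfy $|z(a)|\leq C$ with probability at least
$1-\varepsilon$.
\end{lem}
\begin{proof}
Enlarging $F$, assume that it contains $F_0=\mathbb Q$ or
$\mathbb F_p(t)$. By Noether normalization, $F$ is finite over some
$F_0(x_1,\ldots,x_d)$, and $A$ is integral over
$\mathfrak o[x_1,\ldots,x_d]$. Here $\mathfrak o$ is the ring of
$\Sigma$-integers of $F_0$, for a finite set $\Sigma$ of absolute
values containing the infinite one. Choose uniformly, in turn, an
element $v\in\Sigma$, a point $x$ in the polydisc of radius $r$ in
$(F_0)_v^d$, and an extension of the resulting embedding to
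$z:F\to\overline{(F_0)_v}$. This makes sense because the coordinates of
$x$ are almost surely algebraically independent.

Take $\varepsilon$ small in terms of $|\Sigma|$ and $[F:F_0(x)]$. If
$a$ is as in the statement, each coefficient $f\in\mathfrak o[x]$ of
its characteristic polynomial is bounded, by a constant $C'$ depending
only on $C$, on half of each polydisc. It is enough to show that there
are finitely many such $f$, when $r$ is large.

Let $Y$ be a subset of relative measure at least $\eta$ in the disc of
radius $r$ in $(F_0)_v$. The mean of $\log|x-x_0|$ over $Y$ is at least
$\log(r/c_\eta)$, uniformly in $x_0\in\overline{(F_0)_v}$. So a
polynomial of degree $m$ in one variable which is bounded by $C'$ on
$Y$ has leading coefficient at most $C'(c_\eta/r)^m$. Apply this to one
variable after another, using Fubini's theorem. If $r$ is large,
independently of $C'$, the lexicographically leading term $a_0x^m$ of
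$f\neq0$ satisfies $|a_0|_v\leq C'2^{-|m|}$ for all $v\in\Sigma$. Since
$\prod_{v\in\Sigma}|a_0|_v\geq1$, the degree of $f$ in $x_1$ is
bounded. By symmetry, so are its other degrees.

Polynomials of bounded degree that are bounded by $C'$ on half of a
polydisc have bounded coefficients, by compactness. Finally,
$\mathfrak o$ is discrete in $\prod_{v\in\Sigma}(F_0)_v$.
\end{proof}

\begin{prop}\label{trace}
Suppose that $\Lambda\leq PGL_n(F)^r$ is finitely generated, with $F$ a
finitely generated field. Consider all places given by a coordinate
projection and an embedding of $F$ into a local field. Then some
nonzero $b\in(M_0)_+$ of finite trace commutes with all the
$(\bh_\iota,\bj_\iota)$. If every $t_\iota$ equals $1$, then $b$ can be
chosen $G$-invariant.
\end{prop}
\begin{proof}
Let $E^+$ be the image of $\beta_1\Theta$ in the product of the
one-point compactifications of the $X_\iota$. If $f$ has compact
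support in a finite product of spaces $X_\iota$, then $\Theta(f)$ is
square integrable in the corresponding induced algebra. By the
Howe--Moore theorem, $E^+$ is $G$-invariant. By $(*)$ it commutes with
$\bh_\iota p_1$. It therefore commutes with all translates of this
point, hence with $(\bh_\iota,\bj_\iota)$.

Use the coordinate of $E^+$ on $t_\iota$, and the point $\bh_\iota o$
on $1-t_\iota$, where $o$ is the base point of $X_\iota$. By Lemma
\ref{commute}, this defines a covariant measure $\Xi$ of mass $1$ on
every countable product of spaces $X_\iota$. It commutes with all the
$(\bh_\iota,\bj_\iota)$, and it is $G$-invariant if every $t_\iota$ is
$1$.

Give $X_\iota$ the metric
$d(ho,h'o)=\log\Vert\Ad(h^{-1}h')\Vert$. Apply Lemma \ref{places} to
the ring generated by the entries of $\Ad\Lambda$. We get
$\varepsilon>0$ and a random place such that, for each $C$, only
finitely many $\lambda$ satisfy $d(o,\iota(\lambda)o)\leq C$ with
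probability at least $1-8\varepsilon$.

Fix a normal state $\omega$ on $M_0$. Let $Z_C$ be the set of places at
which $\omega\circ\Xi$ gives mass at least $1-\varepsilon$ to the ball
of radius $C$ about $o$. These sets increase to the set of all places.
Fix $C$ such that $Z_C$ has outer measure at least $1-4\varepsilon$.
Let $(\iota_i)$ be a typical independent sequence for the probability
induced on $Z_C$. Then only finitely many $\lambda$ satisfy
$d(o,\iota_i(\lambda)o)\leq2C$ on a set of indices of upper density at
least $1-4\varepsilon$.

On $\prod_iX_{\iota_i}$, let $g_m(y)$ be the proportion of indices
$i\leq m$ with $d(o,y_i)\leq C$. By Mazur's lemma, suitable convex
combinations of tails of $(g_m)$ converge almost everywhere for
$\omega\circ\Xi$. Let $Y$ be the set where they converge to a limit at
least $1-2\varepsilon$. Since $\int g_m\geq1-\varepsilon$, we have
$b=\Xi(Y)\neq0$. If $\lambda Y$ meets $Y$, then $\lambda$ is one of the
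finitely many elements above. So $\sum_\lambda\alpha_\lambda(b)$ is
bounded, and $\Tr(b)<\infty$.
\end{proof}

Theorems \ref{A} and \ref{B} both follow from the next result.

\begin{thm}\label{main}
Let $\Gamma\in\mathcal C_n$. Let
$\Lambda=\Lambda_1\times\cdots\times\Lambda_r$, where each $\Lambda_i$
is a countable subgroup of $PGL_n(F)$. Let $p\in L(\Lambda)$ be a
nonzero projection and let $\theta:\Gamma\to U(pL(\Lambda)p)$ be a
homomorphism. Assume that, for every $i$ and every $g\in\Lambda_i$,
\begin{equation}\label{mix}
\lim_{\gamma\to\infty}\ \sum_{\lambda\,:\,\lambda_i=g}
|\tau(\theta(\gamma)v_\lambda^*)|^2=0 .
\end{equation}
Then $p=1$, and
$w^*\theta(\Gamma)w\subset\{zv_\lambda\ ;\ z\in\mathbb T,\
\lambda\in\Lambda\}$ for some unitary $w\in L(\Lambda)$.
\end{thm}
\begin{proof}
In case (a), $R$ contains $R_0=\mathbb Z$ or $\mathbb F_p[t]$. We put
$\Gamma_0=SL_n(R_0)$, which is a lattice in $G=SL_n(k)$ for
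$k=\mathbb R$ or $\mathbb F_p((1/t))$. In case (b), let $\Gamma_0$ be
the preimage of $\Gamma$ in $G$. In both cases $\Gamma_0$ has property
(T), and its finite index subgroups are Zariski dense \cite{Ma}. Let
$\Gamma_0$ act on $\mathcal H=p\ell^2(\Lambda)$ through $\theta$, and
let $\Lambda$ act on the right.

\step{Step 1. A finite dimensional subspace.}
Let $\Lambda'=\prod\Lambda_i'$ run through finitely generated subgroups
increasing to $\Lambda$, with Jones projections $e_{\Lambda'}$. The
vectors $pe_{\Lambda'}p\in L^2\langle L(\Lambda),e_{\Lambda'}\rangle$
are almost invariant under $\Ad\theta(\Gamma_0)$. By property (T), for
some $\Lambda'$ there is a nonzero $\Gamma_0\times\Lambda'$-invariant
subspace $\mathcal H'\subset\mathcal H$ of finite dimension over
$L(\Lambda')$. Finite dimension means that $B(\mathcal H')$ contains a
positive trace class operator whose $\Lambda'$-translates sum to $1$.
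So the preceding results apply to $\Lambda'$ and
$M_0=\Ind_{\Gamma_0}^GB(\mathcal H')$.

For each $i$, the infimum of the $t_\iota$ over the places of the
$i$-th coordinate is zero. Otherwise, cut by it, take the fixed points
of $\Lambda''=\prod_{l\neq i}\Lambda_l'$, and apply Proposition
\ref{trace} to $\Lambda'_i$. We would get a nonzero
$\Gamma_0$-invariant vector in
$pL^2\langle L(\Lambda),e_{\Lambda''}\rangle p$. But (\ref{mix})
implies that this representation is mixing.

As functions on $G$, the equivariant random points
$(\bh_\iota,\bj_\iota)$ have the form
$g\mapsto(\bh^0_\iota\,\bj^0_\iota(g)^{-1},\bj^0_\iota)$. Here
$(\bh^0_\iota,\bj^0_\iota)$ is a $\Gamma_0\times\Lambda'$-equivariant
random point in $B(\mathcal H')$, defined on $1-t_\iota$. These
generate an invariant abelian subalgebra of $B(\mathcal H')$, and
countably many of them suffice. By Proposition \ref{trace}, that
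subalgebra commutes with a nonzero trace class operator. So it has a
minimal projection $e$.

For each $i$, choose a place $\iota_i$ of the $i$-th coordinate with
$et_{\iota_i}=0$. Let $(h_i,j_i)$ be the value of its random point on
$e$. The map $(\iota_i)_i$ is injective, so the $\Lambda'$-translates
of $e$ are orthogonal. Hence $e$ has finite rank, and its
$\Gamma_0$-translates fall into finitely many $\Lambda'$-orbits. We
obtain a finite index subgroup $\Gamma_1\leq\Gamma_0$ and a
homomorphism $\delta:\Gamma_1\to\Lambda'$ such that
\begin{equation}\label{delta}
\theta(\gamma)\,(e\mathcal H')\,v_{\delta(\gamma)}^*=e\mathcal H',
\qquad \iota_i(\delta(\gamma))=h_i\,j_i(\gamma)\,h_i^{-1}.
\end{equation}
By Zariski density, the image under $\delta$ of any finite index
subgroup has trivial centralizer in $\Lambda$.

\step{Step 2. The lattice.}
Identify two homomorphisms from finite index subgroups of $\Gamma_0$ to
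$\Lambda$ if they agree on a finite index subgroup. For such a germ
$\eta$, let $\mathcal K_\eta\subset\mathcal H$ be the closed span of
the finite dimensional subspaces that are invariant under
$\xi\mapsto\theta(\gamma)\xi v_{\eta(\gamma)}^*$, for $\gamma$ in some
finite index subgroup. The group $\Gamma_0\times\Lambda$ permutes the
spaces $\mathcal K_\eta$.

They are pairwise orthogonal. Indeed, let $e_1,e_2$ be the projections
onto two such subspaces, for germs $\eta_1,\eta_2$. The function
$\lambda\mapsto\Tr(e_1\alpha_\lambda(e_2))$ vanishes at infinity, and
it is invariant under
$\lambda\mapsto\eta_1(\gamma)\lambda\eta_2(\gamma)^{-1}$. If it is
nonzero at $1$, the orbit of $1$ is finite, so $\eta_1=\eta_2$.

The group $\Lambda$ acts freely on the $\Gamma_0\times\Lambda$-orbit of
$\delta$. Each $\Lambda$-orbit in it contributes
$\dim\mathcal K_\delta\geq1$ to
$\dim_{L(\Lambda)}\mathcal H=\tau(p)\leq1$. So $p=1$, there is a single
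$\Lambda$-orbit, and $\mathcal K_\delta$ is a line. A unit vector $w$
of this line has orthonormal right translates, so it is a unitary of
$L(\Lambda)$. Replace $\theta$ by $w^*\theta(\cdot)w$. Then
$\theta(\gamma)\in\mathbb Tv_{\delta(\gamma)}$ for all
$\gamma\in\Gamma_0$, where $\delta:\Gamma_0\to\Lambda$ now denotes a
homomorphism with the given germ. This settles case (b).

\step{Step 3. The ring.}
Embed $F$ and $k_{\iota_i}$ compatibly in an algebraically closed field
$\Omega_i$. Put $\Omega=\prod\Omega_i$ and
$j=(j_i)_i:R_0\to\Omega$. View $\Lambda$ in $\prod PGL_n(\Omega_i)$. By
(\ref{delta}), after applying an automorphism of this product,
$\delta=j$ on a finite index normal subgroup of $\Gamma_0$. As
centralizers are trivial, $\delta=j$ on $\Gamma_0$.

Let $a\in R$. The matrix $e_{12}(a)$ commutes with $e_{1l}(R_0)$ for
$l\neq1$ and with $e_{l2}(R_0)$ for $l\neq2$. An element of the Fourier
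support of $\theta(e_{12}(a))$ therefore has a finite orbit under
conjugation by the image of each of these groups. So it commutes with
their Zariski closures, and it belongs to $e_{12}(\Omega)$. In the same
way, $\theta(e_{13}(a))$ is supported on $e_{13}(\Omega)$.

Take a countable additive subgroup $A\subset\Omega$ containing both
supports. The two unitaries become functions $f$ and $g$ of modulus one
on the compact group $\hat A$. We have
$$
e_{13}(a)=[e_{12}(a),e_{23}(1)],\qquad
e_{23}(1)e_{12}(x)e_{23}(1)^{-1}=e_{12}(x)e_{13}(-x).
$$
In $L(e_{12}(A)\,e_{13}(A))=L^\infty(\hat A^2)$, these relations give
$$
f(\xi)\overline{f(\xi-\zeta)}=g(\zeta)\quad\text{almost everywhere.}
$$
So $f$ is an eigenvector of almost all translations, hence a multiple
of a character. This says that $\theta(e_{12}(a))$ is a multiple of
some $v_\lambda$. Conjugating by signed permutation matrices, we get
$\theta(\gamma)\in\mathbb Tv_{\delta(\gamma)}$ for all
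$\gamma\in EL_n(R)$, for an extension of $\delta$.

Finally let $\gamma\in\Gamma$. By Suslin's theorem \cite{Su}, $EL_n(R)$
is normal in $GL_n(R)$. So each $\lambda$ in the Fourier support of
$\theta(\gamma)$ satisfies
$\lambda\delta(x)\lambda^{-1}=\delta(\gamma x\gamma^{-1})$ for all $x$
in a finite index subgroup of $\Gamma_0$. There is at most one such
$\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The elements $\theta(u_\gamma)$ tend weakly to $0$, which is
(\ref{mix}) for $r=1$. Theorem \ref{main} gives
$w^*\theta(u_\gamma)w=\chi(\gamma)v_{\delta(\gamma)}$, and $\chi$ and
$\delta$ are necessarily homomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $L(\Gamma)=L(\Lambda)$, with $\Lambda$ arbitrary. Write
$x(\lambda)$ for the Fourier coefficients with respect to $\Lambda$.
Define $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$, and regard
$\Delta$ as an embedding of $L(\Gamma)$ into $L(\Gamma\times\Gamma)$.
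For either coordinate, the sum in (\ref{mix}) equals
$\sum_\lambda|u_\gamma(\lambda)|^2|u_g(\lambda)|^2$. It tends to $0$ by
dominated convergence. So Theorem \ref{main} gives
$$
\Delta(u_\gamma)\,w=\chi(\gamma)\,w\,
(u_{\delta_1(\gamma)}\otimes u_{\delta_2(\gamma)}).
$$
For unitaries $x,y$ and $s,t,s',t'\in\Lambda$, the Cauchy--Schwarz
inequality gives
$$
|\langle\Delta(u_\gamma)(v_s\otimes v_t),\,v_{s'}x\otimes v_{t'}y\rangle|
\leq\max_\lambda|u_\gamma(\lambda)| .
$$
Approximating $w$ in $\Vert\cdot\Vert_2$ by a finite sum, we get
$\inf_\gamma\max_\lambda|u_\gamma(\lambda)|>0$. By
\cite[Theorem 3.1]{IPV}, two ICC groups with the same factor that
satisfy this inequality are unitarily conjugate up to scalars. This is
the assertion.
\end{proof}

\section{Examples}

\subsection{Rings and fields}

For $n\geq3$, the groups $PSL_n(\mathbb Z[x_1,\ldots,x_d])$ and
$PSL_n(\mathbb F_q[t_0,\ldots,t_d])$ are generated by elementary
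matrices \cite{Su}, so they have property (T) \cite{EJ}. By Theorem
\ref{A}, they satisfy Connes' conjecture. So do all lattices in
$PSL_n(\mathbb F_q((t)))$, cocompact or not. Theorem \ref{A} also
covers groups without property (T), such as $PSL_n(\mathbb Q(x))$.

\begin{cor}
If $\Gamma\in\mathcal C_n$, then $L(\Gamma)$ has trivial fundamental
group, and
$\operatorname{Out}L(\Gamma)=
\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\operatorname{Out}\Gamma$.
\end{cor}
\begin{proof}
Apply Theorem \ref{B} with $\Lambda=\Gamma$. It shows that $L(\Gamma)$
embeds in none of its proper corners, and that its automorphisms are
standard. Since $\Gamma$ is ICC, the automorphism given by
$(\chi,\delta)$ is inner only when $\chi=1$ and $\delta$ is inner.
\end{proof}

\begin{cor}
Let $\Gamma$ be as in (a), and let $F$ be a countable field. Then
$L(\Gamma)$ embeds into $L(PGL_n(F))$ if and only if the ring $R$
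embeds into $F$.
\end{cor}
\begin{proof}
A ring embedding gives a group embedding. Conversely, in Step 3 of
Theorem \ref{main} we have $\delta(e_{12}(a))=e_{12}(j(a))$ for an
injective map $j:R\to\Omega$. The commutator relations show that $j$ is
a ring homomorphism. Since $n\geq3$, a transvection in $PGL_n(F)$ has a
unique unipotent lift to $GL_n(F)$. The scalar $j(a)$ is the ratio of
the nilpotent parts of the lifts of $\delta(e_{12}(a))$ and
$\delta(e_{12}(1))$. So $j(a)\in F$.
\end{proof}

\subsection{MASA's coming from subgroups}

The next statement applies in particular to the pairs that satisfy
condition (SS) or (ST) of \cite{JS}. These include the pairs
constructed in \cite{RSS} from flats in symmetric spaces and buildings,
whenever the ambient group is in $\mathcal C_n$.

\begin{cor}\label{masa}
Let $\Gamma\in\mathcal C_n$ and let $\Gamma_0$ be a subgroup such that
$L(\Gamma_0)$ is a MASA. Let $\Lambda_0\leq\Lambda$ be any countable
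groups. Then the inclusions $L(\Gamma_0)\subset L(\Gamma)$ and
$L(\Lambda_0)\subset L(\Lambda)$ are isomorphic if and only if the
pairs $(\Gamma,\Gamma_0)$ and $(\Lambda,\Lambda_0)$ are.
\end{cor}
\begin{proof}
One direction is clear. For the other, Theorem \ref{A} lets us assume
that $\Lambda=\Gamma$ and $wL(\Gamma_0)w^*=L(\Lambda_0)$. The function
$\Lambda_0g\mapsto\Vert w|_{\Lambda_0g}\Vert_2$ is square summable and
$\Gamma_0$-invariant. So $\Gamma_0$ has a finite orbit on
$\Lambda_0\backslash\Gamma$. After conjugating,
$\Gamma_0\cap\Lambda_0$ has finite index in $\Gamma_0$. Every element
of $\Lambda_0$ then has a finite orbit under conjugation by
$\Gamma_0$. The sum over that orbit commutes with $L(\Gamma_0)$, so the
element lies in $\Gamma_0$. Thus $\Lambda_0\subset\Gamma_0$, and
equality holds because $L(\Lambda_0)$ is maximal abelian.
\end{proof}

\subsection{Final remarks}

The hypothesis on $R$ is necessary. If $R$ is infinite and algebraic
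over a finite field, then $PSL_n(R)$ is locally finite, and its factor
is the hyperfinite one. The condition $n\geq3$ cannot be dropped
either: the factor of $PSL_2(\mathbb Z)=\mathbb Z/2*\mathbb Z/3$ is an
interpolated free group factor, and it embeds into its proper corners.

In Theorem \ref{B}, the target consists of matrices of the same size
$n$. This is used in the count of Proposition \ref{tower}, which
produces points of projective space, for which Lemma \ref{pair} holds.
We have not been able to describe the embeddings of
$L(PSL_n(\mathbb Z))$ into $L(PSL_m(\mathbb Z))$ for $m>n$.

\end{document}
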